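\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cut}{cut}

\begin{document}
\title{Fluctuations of the size of nodal domains of a $G(n,p)$ graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $np(1-p)$ be at least a fixed power of $\log n$. We prove that, for every non-leading eigenvector of a $G(n,p)$ graph, the difference between the sizes of the two nodal domains is asymptotically normal with variance $(1-2/\pi)n$. We also prove that, with high probability, the largest nodal domain among all non-leading eigenvectors has $n/2+(\sqrt{1/2-1/\pi}+o(1))\sqrt{n\log n}$ vertices.
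\end{abstract}
\maketitle

\section{Introduction}

The zero set of a Laplace eigenfunction cuts a manifold into regions of constant sign, called nodal domains. For an eigenvector $u$ of the adjacency matrix of a graph, the (strict) nodal domains are the connected components of the subgraphs induced on
\[
P=\{i:u(i)>0\}\qquad\text{and}\qquad N=\{i:u(i)<0\}.
\]
Dekel, Lee and Linial \cite{DLL} showed that in a dense $G(n,p)$ graph, two domains of a non-leading eigenvector cover all but boundedly many vertices. By the work of Arora and Bhaskara \cite{AB}, Nguyen, Tao and Vu \cite{NTV}, and Lopatto and Luh \cite{LL}, there are exactly two domains with high probability when $p\ge n^{-c}$.

Huang and Rudelson \cite{HR} proved that these domains are balanced. For a given bulk eigenvector and $n^{-c}\le p\le1/2$, they obtained $|P|\vee|N|\le(1/2+\eps)n$. For a given edge eigenvector and fixed $p$, they obtained $|P|\vee|N|\le n/2+n^{5/6+\eps}$. Both bounds hold with probability $1-n^{-\delta}$ for a small $\delta$, so they do not cover all eigenvectors at once.

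Their bulk result rests on the asymptotic normality of eigenvector coordinates \cite{BHY}. He, Huang and Wang \cite{HHW} have since proved normality at the edge for $p\ge n^{-1+o(1)}$, with an error $n^{-\eps}$. For Wigner matrices with smooth entries, Benigni and Lopatto \cite{BL} proved joint normality of $n^{1/4-\eps}$ coordinates. Henheik and Knowles \cite{HeK} established optimal isotropic delocalization in the bulk for polylogarithmic degrees. These results do not resolve a sum of $n$ signs on the scale $\sqrt n$. To our knowledge, the order of $|P|-|N|$ had not been determined for any $p$.

We determine it throughout the spectrum. Let $A$ be the adjacency matrix of $G(n,p)$, and let $u_1,\dots,u_n$ be its orthonormal eigenvectors in decreasing order of the eigenvalues. Write $P_\alpha,N_\alpha$ for the sets corresponding to $u_\alpha$, and put $\sigma^2=1-2/\pi$.

\begin{thm}[All eigenvectors]\label{thm:all}
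There is an absolute constant $C_0$ with the following property. Suppose that
\begin{equation}\label{eq:p}
np(1-p)\ge(\log n)^{C_0},
\end{equation}
and fix $D\ge0$ and $\eps>0$. With probability $1-o(n^{-D})$, every non-leading eigenvector has exactly two nodal domains $P,N$, and
\[
\Big||P|-\frac n2\Big|\vee\Big||N|-\frac n2\Big|\le\sqrt{\frac{\sigma^2}2(1+D+\eps)\,n\log n}.
\]
Moreover, in probability,
\[
\max_{2\le\alpha\le n}\frac{|P_\alpha|\vee|N_\alpha|-n/2}{\sqrt{n\log n}}\longrightarrow\sqrt{\frac12-\frac1\pi}.
\]
\end{thm}

\begin{thm}[One eigenvector]\label{thm:one}
Assume \eqref{eq:p}. Let $\alpha=\alpha(n)\in\{2,\dots,n\}$, and choose the sign of $u_\alpha$ by a fair coin. Then
\[
\frac{|P_\alpha|-|N_\alpha|}{\sqrt n}\longrightarrow N\Big(0,\,1-\frac2\pi\Big)\quad\text{in distribution}.
\]
\end{thm}

The variance is that of a uniformly random unit vector orthogonal to $(1,\dots,1)$. Condition \eqref{eq:p} is optimal up to the value of $C_0$, since for $np\le(1-\eps)\log n$ isolated vertices carry eigenvectors. We do not optimize $C_0$, and our argument does not reach $np\asymp\log n$.

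\subsection{Outline of the proof}
There are three steps.

\emph{1. Parity.} If the entries of the matrix were symmetrically distributed, a function that is odd in one row and column would have mean zero. In Section \ref{sec:2} we symmetrize one row at a time and show that each odd vertex gains a factor close to $n^{-1/2}$. This is related to the expansions of unmatched indices in \cite{HK,SX,HHW}.

\emph{2. Smoothing.} In Section \ref{sec:3} we replace the sign by a smooth function, at a cost $o(\sqrt n)$ for all eigenvectors simultaneously. A change of variables makes the relevant Fourier phase exactly linear in one row. We then use the least common denominator method of \cite{RV,V}, and a low-degree expansion in the spirit of \cite{Ber}.

\emph{3. Moments.} In Section \ref{sec:4} we compute the moments of the smoothed sum up to order $\log^2n$. We make two rows Gaussian and rotate them, as in the infinitesimal version of Stein's method \cite{Mec}. Close eigenvalues are treated together.

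The theorems are deduced in Section \ref{sec:5}. The only random matrix inputs are the entrywise local law of \cite{HKM} and the norm bound of \cite{BvH}. Both are stated in the Appendix.

\subsection{Notation}
Put $\ell=\log n$, $q=\sqrt{np(1-p)}$ and $\be=n^{-1/2}(1,\dots,1)$. We write $g$ for a standard normal variable, $m_{sc}$ for the Stieltjes transform of the semicircle law, and $\|\cdot\|_\T$ for the distance to $\Z$. The number $n$ is always large.

A number is \emph{moderate} if its modulus is at most $\ell^C$ for a constant $C$. The letters $K,L,\Lambda\ge1$ denote moderate numbers, and $K$ may grow from line to line. The exponents in a conclusion depend only on the exponents in the hypotheses, and never on $C_0$. Only finitely many exponents occur. We choose $C_0$ last, so that $q$ exceeds every moderate number used below.

\section{Functions of a bordered matrix}\label{sec:2}

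Let $X$ range over real symmetric matrices indexed by $\{0,1,\dots,n\}$ with $X_{00}=0$. Denote its $[n]\times[n]$ block by $H$, and put
\[
v=(X_{0i})_{i\in[n]},\qquad f=np/q\ge q,\qquad \tilde A=H+fvv^\top .
\]
Unless another law is specified, $H=(A-\E A)/q$ and $v=\be$. Then $\tilde A=(A+pI)/q$, $\E H_{ij}^2=1/n$ for $i\ne j$, and $|H_{ij}|\le1/q$.

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $\tilde A$. We normalize eigenvectors by $\|x\|_2^2=n$ and extend them by $x_0=f\langle v,x\rangle$. The norm $\|\cdot\|_2$ always involves only the coordinates in $[n]$. Let $Q$ be the projection onto these coordinates, and set
\[
Z_z=f^{-1}e_0e_0^\top+zQ,\qquad G(z)=(X-Z_z)^{-1},\qquad\cG(z)=(H-z)^{-1}.
\]
For an eigenbasis $(x^\beta)$ we have $(X-Z_{\lambda_\beta})x^\beta=0$, and Schur's formula gives
\begin{equation}\label{eq:schur}
G_{ac}(z)=-f\delta_{a0}\delta_{c0}+\sum_\beta\frac{x^\beta_ax^\beta_c}{n(\lambda_\beta-z)},\qquad
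\det(X-Z_z)=-f^{-1}\det(\tilde A-z).
\end{equation}

\subsection{Tame functions}
Write $\partial_{ac}$ for the derivative in $X_{ac}=X_{ca}$, and $\partial^r$ for any partial derivative of order $r$. A function $F$ is \emph{tame} on a set if there
\[
|\partial^rF|\le((r+1)\ell)^{C(r+1)}\quad\text{for all }r\ge0.
\]
It is \emph{$(\Lambda,L)$-smooth} if $|\partial^rF|\le\Lambda^r$ everywhere for $0\le r\le L$. If $F$ is tame and $|F|\le1$, then for every moderate $L$ it is $(\Lambda,L)$-smooth with a moderate $\Lambda$.

By the formulas of Leibniz and Fa\`a di Bruno, tameness is preserved by averages, by moderate linear combinations, and by composition with tame functions of moderately many variables. It is also preserved by products of moderately many factors, provided that all but boundedly many are bounded by one. The entries of $(X-Z)^{-1}$, for a fixed $Z$, are tame wherever all of them are moderate.

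Fix an even $\omega:\R\to[0,1]$ which equals $1$ on $[-1,1]$, vanishes outside $(-2,2)$, and satisfies $|\omega^{(r)}|\le(Cr^2)^r$. Put $h=\lceil4\ell\rceil$.

\begin{lem}\label{lem:cut}
Let $F_1,\dots,F_M$, $M\le n^4$, be real functions which are uniformly tame on the closed set $\{\max|F_i|\le4\}$. Then $\cut(F)=\omega\big(\sum_i(F_i/2)^{2h}\big)$, extended by zero, is tame. It equals $1$ if $\max|F_i|\le1$, and it is supported in $\{\max|F_i|\le3\}$.
\end{lem}
\begin{proof}
The last two claims are immediate. On the support, H\"older's inequality gives
\[
\sum_i|F_i/2|^{2h-s}\le2M^{s/2h}\le2e^s\qquad(0\le s\le2h).
\]
By Fa\`a di Bruno's formula, the argument of $\omega$ is tame there.
\end{proof}

\subsection{The parity lemma}
Let $D_i$ be the diagonal matrix changing the sign of coordinate $i$. Let $U\subset[n]$ and $T\subset[n]\setminus U$. We call $F$ \emph{$T$-odd outside $U$} if $F(D_iXD_i)=-F(X)$ for $i\in T$, and $F(D_iXD_i)=F(X)$ for $i\in[n]\setminus(T\cup U)$.

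A law of $X$ is \emph{$U$-admissible} if the entries are independent up to symmetry, $|X_{0i}|\le n^{-1/2}$ for all $i$, and
\[
\E X_{ij}=0,\qquad \E|X_{ij}|^3\le 2/(nq)
\]
for all distinct $i,j\in[n]$ that are not both in $U$.

\begin{lem}\label{lem:parity}
Let $|T|$ and $|U|$ be moderate. Let $F$ be $(\Lambda,3L)$-smooth and $T$-odd outside $U$. Under any $U$-admissible law,
\[
|\E F|\le\rho^{|T|}+e^{-L},
\]
where $\rho=2\Lambda/\sqrt n$, or $\rho=n^{-1/2}$ if $F$ depends only on $H$. For the original law, $U=\emptyset$ and $T=\{1\}$,
\begin{equation}\label{eq:one}
\E F=n^{-1/2}\,\E\,\partial_{01}F+O\big(\Lambda(nq)^{-1/2}+e^{-L}\big).
\end{equation}
\end{lem}
\begin{proof}
View the off-diagonal entries as edges. Split the law $\nu$ of an edge into its even and odd parts $\nu^+,\nu^-$, so that $\nu^+$ is the symmetrized law. Let the edge have an endpoint in $[n]\setminus U$. If it avoids $0$, then by Taylor's formula integration against $\nu^-$ amounts to integrating a third derivative against a measure of total variation at most $1/(nq)$. If it contains $0$, the same holds with a first derivative and total variation at most $n^{-1/2}$.

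Consider an integral of $F$ in which each edge carries $\nu$, $\nu^+$ or $\nu^-$. Call the edges of the last kind \emph{marked}. Call $i\in[n]\setminus U$ a \emph{defect} if $\mathbf 1_{i\in T}$ plus the number of marked edges at $i$ is odd.

Given a defect $i$, replace $\nu$ by $\nu^+$ on the edges at $i$, one at a time, beginning with $\{0,i\}$. The final integral vanishes by the symmetry $D_i$. So the initial one is a sum of integrals with one new marked edge $\{i,j\}$, at most one for each $j$. Start from $\E F$ and repeat this step until there are no defects or there are $L$ marked edges.

Put $\kappa=\Lambda^3/\sqrt q$. Give a marked edge weight $\kappa/n$ if it avoids $0$, and weight $\Lambda/\sqrt n$ otherwise. The latter is replaced by zero if $F$ depends only on $H$. Each integral is bounded by the product of its weights, with an extra factor $q^{-1/2}$ if some marked edge avoids $0$. One step multiplies the total weight by at most $\kappa+\Lambda/\sqrt n\le1/e$. Hence the integrals with $L$ marked edges contribute at most $e^{-L}$.

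The number of defects drops by one if $j\in U\cup\{0\}$, drops by two if $j$ is a defect, and is otherwise unchanged. Since
\[
\frac12+\kappa+\frac{\kappa|U|}{n\rho}+\frac{\kappa|T|}{n\rho^2}\le1,
\]
the sum of $(\text{weight})\cdot\rho^{\#\text{defects}}$ never increases. It starts at $\rho^{|T|}$, which proves the first claim.

If $T=\{1\}$, only one terminal integral has no marked edge avoiding $0$. It is the first one, and it equals $n^{-1/2}\E\partial_{01}F+O(\Lambda^2/n)$. This gives \eqref{eq:one}.
\end{proof}

The proof of \eqref{eq:one} uses the derivative bounds only in $L^1$. The relevant laws are obtained by symmetrizing entries in at most $L$ of the rows $1,\dots,n$, and setting at most $L$ entries to constants of modulus at most $1/q$ (at most $n^{-1/2}$ in row $0$).

\begin{cor}\label{cor:sum}
Let $k$ and $|U|$ be moderate. For $i\in[n]\setminus U$, let $F_i$ be real, $(\Lambda,7k\ell)$-smooth and $\{i\}$-odd outside $U$. Under any $U$-admissible law, $\|\sum_iF_i\|_{L^{2k}}\le9k^2\Lambda\sqrt n$.
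\end{cor}
\begin{proof}
Expand the $2k$-th power. There are at most $(2k)^{2k}$ patterns of coincidences among the indices. A pattern with $s$ singletons is realized by at most $n^{k+s/2}$ tuples. By Lemma \ref{lem:parity}, each of them contributes at most $(4k\Lambda/\sqrt n)^s+n^{-2k}$.
\end{proof}

\subsection{Typical spectral properties}
The following two statements are proved in the Appendix.

\begin{prop}\label{prop:iso}
For any moderate $K,L$ there is a moderate $K'$ such that, for deterministic unit vectors $y,y'$, with probability at least $1-e^{-L}$,
\[
|\langle y,\cG(z)y'\rangle-m_{sc}(z)\langle y,y'\rangle|\le1/K\quad\text{for all }z=E+\ii K'/n,\ |E|\le6.
\]
There is also a moderate $K_0\ge10$ such that, with $\eta=K_0/n$ and with probability at least $1-e^{-\ell^5}$,
\begin{equation}\label{eq:typ}
\|H\|\le3\quad\text{and}\quad|G_{ac}(E+\ii\eta)|\le10\quad\text{for all }0\le a,c\le n,\ |E|\le6.
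\end{equation}
\end{prop}

We call $X$ \emph{typical} if \eqref{eq:typ} holds. In this case $\lambda_1\ge f-3$, and $|\lambda_\alpha|\le3$ for $\alpha\ge2$ by interlacing. Taking imaginary parts in \eqref{eq:schur} shows that every non-leading eigenvector satisfies
\begin{equation}\label{eq:deloc}
|x_a|\le K_0\qquad(0\le a\le n).
\end{equation}

\begin{lem}\label{lem:gap}
There is a moderate $K_1$ such that for $1\le r\le\ell$, $2\le\alpha\le n-2r+1$ and moderate $1/\delta$,
\[
\P(\lambda_\alpha-\lambda_{\alpha+2r-1}\le\delta/n)\le(K_1\delta)^{r^2}+e^{-\ell^4}.
\]
\end{lem}

\section{Smoothing the sign}\label{sec:3}

Set $s_1(x)=\frac1\pi\int\frac{\sin\tau x}\tau\,\omega(\tau)\,d\tau$. This is an odd bounded function which tends to $1$ at $+\infty$ and satisfies $|s_1^{(r)}|\le C2^r$.

\begin{prop}\label{prop:smooth}
There is a moderate $t_0\ge\ell$ such that the following holds with $s(x)=s_1(t_0x)$. With probability at least $1-e^{-\ell^2}$, the matrix $X$ is typical, every non-leading eigenvector $x$ has exactly two nodal domains, and
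\[
\Big|2|P|-n-\sum_{i=1}^ns(x_i)\Big|\vee\Big|2|N|-n+\sum_{i=1}^ns(x_i)\Big|\le\frac{\sqrt n}\ell.
\]
\end{prop}

\subsection{Representation of eigenvectors}
Put $m=\lceil K_0\ell^2\rceil$. A \emph{frame} is a triple $(E,V,j_0)$. Here $E\in n^{-10}\Z\cap[-4,4]$, $j_0\in[n]$, and $V$ is a sum of at most $m$ matrices $\pm(e_a\pm e_c)(e_a\pm e_c)^\top$. There are at most $n^{Cm}$ frames. Given a frame, let $U$ consist of $0$, $j_0$ and the indices occurring in $V$, and write
\[
R=(X-Z_E-V)^{-1}.
\]
The next lemma is a form of the maximal volume principle, cf.\ \cite{GT}.

\begin{lem}\label{lem:frame}
Let $X$ be typical and let $x$ be a non-leading eigenvector. There are a frame and $b\in\R^U$ with
\[
\max|R_{ac}|\le100m,\qquad|x_{j_0}|\ge1,\qquad\|b\|_\infty\le4mK_0,\qquad\|x-Rb\|_\infty\le n^{-6}.
\]
\end{lem}
\begin{proof}
Choose a grid point $E$ within $n^{-8}$ of the eigenvalue $\lambda$ of $x$, and at distance at least $n^{-10}/2$ from the spectrum. Put $z=E+\ii\eta$. By \eqref{eq:schur} and \eqref{eq:typ},
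\[
\log\frac{|\det(X-Z_z)|}{|\det(X-Z_E)|}\le C\ell\sum_\beta\frac{\eta^2}{(\lambda_\beta-E)^2+\eta^2}\le10C\ell K_0\le m.
\]
Start with $V=0$. If $|R_{ac}|>100m$, then one of $y=e_a\pm e_c$ has $|y^\top Ry|>200m$. Adding $yy^\top$ to $V$ with a suitable sign multiplies $|\det(X-Z_E-V)|$ by at least $200m$.

Suppose that $m$ such steps are made. Since $Q\ge0$, passing from $E$ to $z$ does not decrease the modulus of the determinant. Sylvester's identity and \eqref{eq:typ} therefore give
\[
(200m)^m|\det(X-Z_E)|\le|\det(X-Z_z-V)|\le(41m)^m|\det(X-Z_z)|,
\]
a contradiction. So the procedure stops earlier. Take $b=-Vx$, and note that $x=Rb+(\lambda-E)RQx$. The index $j_0$ exists because $\|x\|_2^2=n$.
\end{proof}

Fix a frame and write $y=Rb$. Using Lemma \ref{lem:cut}, choose a tame $\chi(X,b)\in[0,1]$ which equals $1$ when
\[
\max|R_{ac}|\le100m,\qquad\|b\|_\infty\le5mK_0,\qquad|y_{j_0}|\ge1/2,\qquad\|y\|_2^2\ge n/2,
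\]
and on whose support these bounds hold up to a factor $4$.

Put $k_0=m\lceil\ell^3\rceil$. Let $\mathcal F(X,y)$ be real and $n^3$-Lipschitz in $y$ for the maximum norm. Suppose that for every frame
\begin{equation}\label{eq:red}
\E\int_{\R^U}\big(\chi\,\mathcal F(X,Rb)\big)^{2k_0}\,db\le M^{2k_0}.
\end{equation}
Then the probability that $X$ is typical and some non-leading eigenvector has $|\mathcal F(X,x)|>eM+1$ is at most $e^{-k_0}$. Indeed, by Lemma \ref{lem:frame}, such an eigenvector forces the integral to exceed $n^{-6|U|}(eM)^{2k_0}$ for some frame. Markov's inequality and a union bound give the claim.

We may also multiply $\chi$ by a further tame factor depending on $y$. The conclusion then concerns those $x$ for which this factor equals $1$ whenever $\|y-x\|_\infty\le n^{-5}$.

\subsection{Arithmetic structure}
For $y\in\R^n$ put $d_y(\theta)=\big(\frac1n\sum_c\|\theta y_c\|_\T^2\big)^{1/2}$. For a Bernoulli$(p)$ variable $\xi$, we will use
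\begin{equation}\label{eq:char}
|\E e^{2\pi\ii\theta\xi}|\le\exp\big(-8(q^2/n)\|\theta\|_\T^2\big).
\end{equation}

\begin{lem}\label{lem:lcd}
Fix $|E|\le4$, a set $W$ of moderate size, and a moderate $K$. Put $\delta=(K\ell)^{-3}$. For any moderate $L$, the following holds with probability at least $1-e^{-L}$. If $\|y\|_\infty\le K$, $\|y\|_2\ge\sqrt n/K$, and $(H-E)y$ is constant outside $W$, then
\[
d_y(\theta)\ge\min(|\theta|/K,\delta)\qquad\text{for }|\theta|\le n^2.
\]
\end{lem}
\begin{proof}
By \eqref{eq:norm} we may assume $\|H\|\le3$. For $|\theta|\le1/(2K)$ we have $d_y(\theta)\ge|\theta|/K$. If the claim fails, let $\theta_0\in[1/(2K),n^2]$ be minimal with $d_y(\theta_0)\le\delta$.

Let $z\in\Z^n$ be nearest to $\theta_0y$, and let $M\in[2K\theta_0,4K\theta_0)$ be a power of two. Then $\|z\|_\infty\le M\le n^3$. Since $d_z(t)\ge d_y(t\theta_0)-|t|\delta$, minimality gives
\begin{equation}\label{eq:z}
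d_z(t)\ge\phi(t):=\min\Big(\frac{|t|M}{8K^2},\frac\delta2\Big)\qquad(|t|\le1/2).
\end{equation}
Outside $W$, the vector $(H-E)z$ is within $8\delta\sqrt n$ of a constant vector with value $\gamma\in n^{-1}\Z$, $|\gamma|\le n^3$. So, given $z$ and $\gamma$, the restriction of the integer vector $Az$ to $[n]\setminus W$ has at most $(Cq\delta)^n$ possible values.

Fix $z$ satisfying \eqref{eq:z}. There is a set $J$ with $|J|\le2n/\ell$ and
\[
\frac1n\sum_{c\in J}\|tz_c\|_\T^2\ge\frac{\phi(t)^2}{4\ell}\qquad(|t|\le1/2).
\]
To see this, include each index with probability $1/\ell$. For $|t|\ge1/(2M)$ we have $\phi(t)=\delta/2$, and Chernoff's bound on a grid of mesh $n^{-5}$ applies. Smaller $t$ follow from $t=1/(2M)$ by homogeneity.

The sums $\sum_{c\in J}A_{ic}z_c$ for $i\notin J\cup W$ are independent of each other and of the entries with both indices outside $J$. There are at least $n-3n/\ell$ of them. By \eqref{eq:char} and Fourier inversion, their atoms are at most
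\[
\int_{-1/2}^{1/2}e^{-2q^2\phi(t)^2/\ell}\,dt\le\frac{CK^2\sqrt\ell}{qM}.
\]
Given $M$ and $\gamma$, a union bound over $z$ therefore gives probability at most
\[
(3M)^n(Cq\delta)^n\Big(\frac{CK^2\sqrt\ell}{qM}\Big)^n(qM)^{3n/\ell}\le(C'\delta K^2\sqrt\ell)^n\le e^{-2n}.
\]
It remains to sum over $M$ and $\gamma$.
\end{proof}

\subsection{An oscillatory integral}

\begin{lem}\label{lem:osc}
Fix a frame and a set $W\subset\{0,\dots,n\}$ of moderate size. Let $B\subset W$ with $|B|\le2$, and let $j\in B\setminus\{0\}$. Let $\tau,b$ be supported in $W$, with $b_B=0$, where $b$ and the coordinates of $\tau$ outside $B$ are fixed and moderate. Let $F(X,\tau_B)$ be tame, and suppose that on its support
\[
\max|R_{ac}|\le K,\quad\|\tau\|_\infty\le K,\quad|\det R_{BB}|\ge\frac1K,\quad|(R\tau)_j|\ge\frac1K,\quad\|Rb\|_2^2\ge\frac nK.
\]
For every moderate $L$ there is a moderate $t_0$ such that
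\[
\Big|\E\int F\,e^{\ii t\langle\tau,Rb\rangle}\,d\tau_B\Big|\le e^{-L}\qquad(t_0\le t\le n).
\]
\end{lem}
\begin{proof}
It suffices to obtain the bound $n^Ce^{-L}$. Put $y=Rb$, and let $1/\eps$ be a large moderate number. If $\|y_B\|_\infty\ge\eps$, then $L$ integrations by parts in $\tau_B$ make the integral negligible for large $t_0$. So we may insert $\prod_{a\in B}\omega(y_a/\eps)$ into $F$.

Let $R'$ be the inverse of $X-Z_E-V$ with the rows and columns in $B$ removed, padded by zeros. Put $y'=R'b$. Schur's formula gives
\[
y=y'+R_{\cdot B}R_{BB}^{-1}y_B,\qquad R_{BB}^{-1}y_B=-\big((X-Z_E-V)y'\big)_B.
\]
For small $\eps$, it follows that $\|y'\|_\infty\le K$ and $\|y'\|_2^2\ge n/K$ on the support, with a larger $K$. Moreover, $(H-E)y'$ equals $-y'_0/\sqrt n$ outside $W\cup U$.

Change variables from $\tau_B$ to $\theta=(R\tau)_B$. The new amplitude $\tilde F=F/|\det R_{BB}|$ is tame in $(X,\theta)$, and $1/K\le|\theta_j|\le K$ on its support. The phase becomes
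\[
\langle\tau,Rb\rangle=\langle\tau,y'\rangle-\big\langle\theta,\big((X-Z_E-V)y'\big)_B\big\rangle.
\]
Fix $\theta$, and condition on all entries except $H_{jc}$, $c\in[n]\setminus B$. Then $y'$ is fixed, and the phase is a constant minus $\theta_j\sum_cH_{jc}y'_c$.

If $y'$ violates the conclusion of Lemma \ref{lem:lcd}, then $\tilde F$ is nonzero only on the exceptional event of that lemma. This case contributes at most $Ke^{-L}$. We may thus assume that $y'$ satisfies the conclusion.

Choose $\Lambda$ with $|\partial^r\tilde F|\le\Lambda^{r+1}$ for $r\le L$. Put $\vartheta=t\theta_j/(2\pi q)$. Let $J$ consist of the $\lfloor n/(e\Lambda)^2\rfloor$ indices $c\in[n]\setminus B$ with the largest $\|\vartheta y'_c\|_\T$. Then
\[
\mathcal V:=\frac{8q^2}n\sum_{c\in J}\|\vartheta y'_c\|_\T^2\ge\frac{\min(t,q)^2}{K\Lambda^2}.
\]
Condition also on $H_{jc}$ for $c\notin J$, and expand in the orthonormal basis:
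\[
\tilde F=\sum_{I\subset J}a_I\prod_{c\in I}\sqrt nH_{jc}.
\]
For $|I|=L$, the sum of $|a_{I'}|^2$ over $I'\supset I$ is the mean square of a normalized finite difference of order $L$. It is at most $n^{-L}\Lambda^{2L+2}$. Hence
\[
\sum_{|I|\ge L}|a_I|^2\le|J|^Ln^{-L}\Lambda^{2L+2}\le\Lambda^2e^{-2L}.
\]
By \eqref{eq:char}, each of the at most $n^L$ other terms contributes at most $\Lambda e^{L-\mathcal V}$. These are negligible when $t_0$ and $q$ are large. Integrating over $\theta$ completes the proof.
\end{proof}

\subsection{High frequencies}

\begin{lem}\label{lem:high}
Let $\varphi(x)=\int\hat\varphi(\tau)e^{\ii\tau x}d\tau$ be real, where $\hat\varphi$ is tame, bounded by $1/6$, and supported in $1\le|\tau|\le4$. Let $t_1\ge1$ and $1/\delta\ge1$ be moderate. There is a moderate $t_0$ such that for each $t\in[t_0,n]$, the following holds outside an event of probability $e^{-k_0}$. If $X$ is typical, then every non-leading eigenvector with $\#\{i:|x_i|\le3/t_1\}\le\delta n$ satisfies
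\[
\Big|\sum_{i=1}^n\varphi(tx_i)\Big|\le Ck_0\sqrt{\delta n}.
\]
\end{lem}
\begin{proof}
We check \eqref{eq:red} after multiplying $\chi$ by $\omega\big(\frac1{\delta n}\sum_i\omega(t_1y_i)\big)$. Since $|\varphi|\le1$, the indices in $U$ can be dropped. Since $|\varphi(x)|\le K/|x|$, for large $t_0$ we have $1+\sum_i\varphi(ty_i)^2\le4\delta n$ on the support of $\chi$.

Expand the $2k_0$-th power. The tuples in which every index is repeated contribute at most $n^{|U|}(2k_0)^{2k_0}(4\delta n)^{k_0}$. It suffices to bound the contribution of each remaining tuple by $n^{-2k_0}$.

Let $T\subset[n]\setminus U$ be the set of indices of such a tuple, and let $j\in T$ occur exactly once. Its contribution is
\begin{equation}\label{eq:tuple}
\E\int_{\R^U}\int_{\R^T}\chi^{2k_0}\,\Psi(\tau)\,e^{\ii t\langle\tau,Rb\rangle}\,d\tau\,db.
\end{equation}
Here $\Psi$ is a product of convolution powers of $\hat\varphi$. It is tame and supported where $\|\tau\|_\infty\le8k_0$ and $|\tau_j|\ge1$. The domain of integration has volume at most $n^{3k_0}$. Take $L=\lceil10k_0\ell\rceil$.

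Put $\xi=R\tau$. On $[n]$ we have $(H-E)\xi=\tau+V\xi-\xi_0\be$. Apply $\cG(z)$ with $z=E+\ii\eta'$, where $\eta'=K'/n$ is supplied by Proposition \ref{prop:iso} for a sufficiently high precision. As $j\notin U$, outside an event of probability $n^Ce^{-L}$ we get, on the whole support,
\[
|\xi_j+\ii\eta'(\cG(z)\xi)_j-m_{sc}(z)\tau_j|\le1/100.
\]
Now $|m_{sc}(z)|\ge1/6$, and $\|\cG(z)e_j\|_2^2\le2/\eta'$ by Ward's identity. Therefore
\begin{equation}\label{eq:dich}
|\xi_j|\ge1/20\qquad\text{or}\qquad\|\xi\|_2^2\ge n/(800K').
\end{equation}

In the first case, $|R_{jc}|\ge K^{-2}$ for some $c\in T$, where $K$ also bounds the entries of $R$. Then either $|R_{jj}|\ge K^{-5}/2$, or $c\ne j$ and $|R_{jj}R_{cc}-R_{jc}^2|\ge K^{-4}/2$. So the support conditions of Lemma \ref{lem:osc} hold with $B=\{j\}$ or $B=\{j,c\}$.

In the second case we use $|(Rb)_{j_0}|\ge1/8$. The same argument gives a set $B\subset U$ containing $j_0$ for which these conditions hold with the roles of $\tau$ and $b$ exchanged.

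There are moderately many alternatives for $B$. For the $i$-th one, choose $\kappa_i\in[0,1]$, tame on the support of $\chi\Psi$, which equals $1$ when its inequalities hold and is supported where they hold up to a factor $2$. The functions $\kappa_i\prod_{i'<i}(1-\kappa_{i'})$ sum to one whenever \eqref{eq:dich} holds. Insert them into \eqref{eq:tuple} and apply Lemma \ref{lem:osc} to each piece. The total is at most $n^{3k_0+C}e^{-L}\le n^{-2k_0}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
For $t_0\le t_*\le n^{2/3}$ consider
\[
\phi_1(x)=2\P(g\le t_*x)-1=\frac1\pi\int\frac{\sin\tau x}\tau e^{-\tau^2/2t_*^2}d\tau,\qquad\phi_2(x)=e^{-t_*^2x^2/2}.
\]
Split their Fourier integrals using
\[
1=\omega(\tau/t_0)+\sum_{t=2^it_0,\ i\ge0}\big(\omega(\tau/2t)-\omega(\tau/t)\big).
\]
The low frequency parts are $s_1(t_0x)+O(t_0/t_*)$ and $O(t_0/t_*)$, respectively. The parts with $t>t_*\ell$ sum to $O(1/n)$. Each of the other $O(\ell)$ parts equals $C\varphi(tx)$, with $\varphi$ as in Lemma \ref{lem:high} and uniform tameness bounds.

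First apply that lemma with $\delta=1$, and call the resulting threshold $t_0'$. Put $\delta=k_0^{-2}\ell^{-6}$ and $t_1=\ell t_0'/\delta$. Using $\phi_2$ with $t_*=t_1$, we find that all non-leading eigenvectors satisfy
\[
\#\{i:|x_i|\le3/t_1\}\le C\big(nt_0'/t_1+k_0\ell\sqrt n\big)\le\delta n.
\]
Now apply the lemma with these $\delta,t_1$, and let $t_0\ge\ell$ be the new threshold. With $t_*=n^{2/3}$ we obtain
\[
\Big|\sum_i(\phi_1\pm\phi_2-s)(x_i)\Big|\le C\big(\ell k_0\sqrt{\delta n}+t_0n^{1/3}\big)\le\sqrt n/\ell.
\]
The size estimates follow from
\[
\phi_1-\phi_2\le2\cdot\mathbf 1_{x>0}-1\le2\cdot\mathbf 1_{x\ge0}-1\le\phi_1+\phi_2.
\]

It remains to count the domains. The expansion argument at the end is in the spirit of \cite{DLL,AB}. Fix $j$, and apply \eqref{eq:red} to $\mathcal F=\sum_cH_{jc}y_c^2$, with $y_c^2$ truncated outside a moderate range. For any $F$ we have $|\E H_{jc}F|\le n^{-1}\sup|\partial_{jc}F|$, and $\E|H_{jc}|^r\le1/n$ for $r\ge2$. So in the expansion of $(\sum_cH_{jc}\chi y_c^2)^{2k_0}$ every distinct index gives a factor $1/n$, and \eqref{eq:red} holds with a moderate $M$. Thus, for all $j$ and all non-leading eigenvectors,
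\[
\sum_{c\sim j}x_c^2=p(n-x_j^2)+O(Kq)\ge np/2,\qquad\Big|\sum_{c\sim j}x_c\Big|\le4qK_0.
\]
The second bound is the eigenvalue equation. By \eqref{eq:deloc} and $np\ge q^2$, every vertex has at least $np/K$ neighbors in $P$ and at least $np/K$ neighbors in $N$.

If $Y$ is a component of $P$, then $|Y|np/K\le p|Y|^2+3q|Y|$, since $\|H\|\le3$. Hence $|Y|\ge n/(2K)$. Two different components $Y,Y'$ would satisfy $p|Y||Y'|\le3q\sqrt{|Y||Y'|}$, which is impossible because $q/p\le n/q$. The same applies to $N$.
\end{proof}

\section{Moments of the smoothed sum}\label{sec:4}

Put $\psi(x)=s(x)-x\,\E[gs(g)]$. Since $t_0\to\infty$,
\[
\sigma_n^2:=\E\psi(g)^2\longrightarrow1-2/\pi.
\]
Write $\mu_k=(2k-1)!!\,\sigma_n^{2k}$. Note that $\mu_k\ge1/3$ for all $k$.

\subsection{A random vector in a cluster}
Put $r_0=\lceil\sqrt\ell\rceil$ and $\delta_0=1/(K_1\ell)$. Fix an interval $I\subset\{2,\dots,n\}$ with $|I|\le2r_0$. Call it \emph{separated} if
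\[
|\lambda_\beta-\lambda_\gamma|\ge\delta_0/(2r_0n)\qquad\text{for all }\beta\in I,\ \gamma\notin I.
\]
Let $\Pi$ be the corresponding spectral projection of $\tilde A$. Let $\zeta\in\R^n$ have independent $N(0,1/n)$ coordinates and be independent of $X$. Set
\[
\nu=n\|\Pi\zeta\|_2^2,\qquad x=\frac{n\Pi\zeta}{\sqrt\nu},\qquad\Gamma=\sum_{\beta\in I,\,\gamma\notin I}\frac1{n^2(\lambda_\beta-\lambda_\gamma)^2}.
\]
Given $X$, the vector $x$ is uniform on the sphere of radius $\sqrt n$ in the range of $\Pi$. It is independent of $\nu$, which has the chi-square law with $|I|$ degrees of freedom. By \eqref{eq:typ}, there is a moderate $K_2$ such that $\Gamma\le K_2$ whenever $X$ is typical and $I$ is separated.

From now on, sign changes and rotations act on $X$ and $\zeta$ together, while $\partial$ refers to $X$ only. Lemma \ref{lem:parity} and Corollary \ref{cor:sum} still apply, since $\zeta$ can be integrated out first.

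Write $G_{a*}=\sum_iG_{ai}\zeta_i$, and let $\mathcal Z=(\eta\Z\cap[-6,6])+\ii\eta$. Call $(X,\zeta)$ typical if $X$ is typical and all $|G_{a*}|\le\ell^3$ on $\mathcal Z$. Given a typical $X$, this fails with probability at most $e^{-\ell^5}$.

Let $\chi_0$ be the product of $\omega(\Tr(H/4)^{2h})$ and the function $\cut$ applied to the real and imaginary parts of all $G_{ac}(z)/\ell^4$ and $G_{a*}(z)/\ell^4$, $z\in\mathcal Z$. It is tame, it equals $1$ near every typical pair, and $\|H\|\le5$ on its support. In this section and the next,
\[
\chi=\chi_0\cdot\omega(\Gamma/K_2)\cdot(1-\omega(\ell\nu)).
\]
The last two factors are invariant under rotations of $\R^n$.

\begin{lem}\label{lem:tame}
The function $\chi$ is tame, and the coordinates of $x$ are tame on its support.
\end{lem}
\begin{proof}
At a point of the support, the eigenvalues indexed by $I$ lie in $[-5,5]$ and are at distance at least $1/(Kn)$ from the others. Let $\mathcal C$ be the boundary of the union of the discs of radius $1/(2Kn)$ around them. For $z\in\mathcal C$, take $z'\in\mathcal Z$ with $|z-z'|\le3\eta$. Then
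\[
G(z)-G(z')=(z-z')G(z)QG(z'),\qquad\|G(z)e_a\|_2\le(1+6Kn\eta)\|G(z')e_a\|_2.
\]
So all $G_{ac}(z)$ and $G_{a*}(z)$ are moderate, and hence tame, on $\mathcal C$.

Keep $\mathcal C$ fixed for nearby matrices. Its length is a moderate multiple of $1/n$. Cauchy's formula therefore shows that $n\Pi_{ij}$ and $n(\Pi\zeta)_i$ are tame. So are $\nu=\frac1n\sum_i(n\Pi\zeta)_i^2$ and
\[
\Gamma=\frac1{2\pi\ii n^2}\oint_{\mathcal C}\Tr(z-\tilde A)^{-1}\,\Tr\big[(1-\Pi)(\tilde A-z)^{-2}\big]\,dz.
\]
Finally, $\nu\ge1/\ell$ on the support.
\end{proof}

Define
\[
\psi_i=\chi\,\psi(x_i),\qquad S=\sum_{i=1}^nX_{0i}\psi_i.
\]
The function $\psi_i$ is tame and $\{i\}$-odd, and $S$ is invariant under every $D_i$. Primes will denote the same objects for a second interval $I'$, disjoint from $I$, with the same $\zeta$.

\begin{prop}\label{prop:mom}
Uniformly in $I,I'$ and $0\le k,k'\le\ell^2$,
\[
\E S^{2k}S'^{2k'}\le(1+o(1))\mu_k\mu_{k'},\qquad\E S^{2k}=(\E\chi^{2k}+o(1))\mu_k.
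\]
\end{prop}

\subsection{Changing a few rows}
Fix $k,k'\le\ell^2$, and put $w=(1+S^{2k})(1+S'^{2k'})$. Call $F$ \emph{dominated} if for each moderate $L$ there is a moderate $\Lambda$ such that
\[
\E|\partial^rF|\le\Lambda^{r+1}\,\E w\qquad(r\le L)
\]
under every $U$-admissible law with $|U|\le L$. Both expectations refer to that law.

An \emph{odd sum} is an expression $Y=\sum_iX_{0i}F_i$, where the $F_i$ are uniformly tame and $F_i$ is $\{i\}$-odd outside $\{1,2\}$ for $i\ge3$. Examples are $S$ and
\[
S_1=\sum_{i\ge2}X_{0i}\psi_i,\qquad S_2=\sum_{i\ge3}X_{0i}\psi_i.
\]
These three sums differ by at most $K/\sqrt n$.

A derivative $\partial^rY$ equals $\sum_iX_{0i}\partial^rF_i$ plus at most $r$ derivatives of single functions $F_i$. Condition on row $0$, and add to $U$ the indices $1,2$ and those occurring in $\partial^r$. Corollary \ref{cor:sum} and Markov's inequality then give the following. For any moderate $L,L'$ there is a moderate $\Lambda$ such that
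\[
|\partial^rY|\le\Lambda^{r+1}\quad\text{for all derivatives of order }r\le L,
\]
outside an event of probability $e^{-L'}$. These derivatives never exceed $n\Lambda^{r+1}$.

Take $L'=C(k+k'+L)\ell$ and apply Fa\`a di Bruno's formula. It follows that a product is dominated if its factors are:
\begin{itemize}
\item a tame function;
\item boundedly many odd sums or their first derivatives;
\item a power, of order at most $2k$, of one of $S,S_1,S_2$;
\item a power, of order at most $2k'$, of one of $S',S_1',S_2'$.
\end{itemize}
In particular, $w$ is dominated.

\begin{lem}\label{lem:comp}
Replace at most $Ln$ off-diagonal entries of $H$ by symmetrized or $N(0,1/n)$ variables. Replace at most $L$ off-diagonal entries of $X$ by variables bounded by $1/q$ (by $n^{-1/2}$ in row $0$). Let $\E^*$ refer to the resulting law with independent entries. Then $\E^*w\le2\E w$, and $|\E^*F-\E F|\le Kq^{-1}\E w$ for every dominated $F$.
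\end{lem}
\begin{proof}
Replace the entries one at a time. Let $W(u)$ be the current expectation of $w$ when the entry being replaced is set to $u$. Domination gives $|W'|\le KW$, so
\[
e^{-K|u|}W(0)\le W(u)\le e^{K|u|}W(0).
\]
In particular, $W(0)$ is at most twice the current expectation of $w$.

A replacement of the first kind preserves two moments. By Taylor's formula, it changes the expectation of a dominated function by at most $KW(0)/(nq)$. A replacement of the second kind changes it by at most $KW(0)/q$. Applying this to $w$ gives the first claim at every intermediate step. Summing the changes for $F$ gives the second.
\end{proof}

Together with the remark after Lemma \ref{lem:parity}, this shows that every dominated $\{1\}$-odd function satisfies
\begin{equation}\label{eq:step}
\sqrt n\,\E F=\E\,\partial_{01}F+O(Kq^{-1/2})\,\E w.
\end{equation}

\subsection{Rotating two rows}

\begin{lem}\label{lem:rot}
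Let $\Phi=\chi^jS_1^aS_1'^{a'}$, where $j\ge1$ is moderate, $a\le2k$ and $a'\le2k'$. Then each of
\[
\E\,\partial_{01}[\psi(x_1)\Phi],\qquad\E[(\psi(x_1)^2-\sigma_n^2)\Phi],\qquad\E[\psi(x_1)\psi(x_1')\chi'\Phi]
\]
is $O(K/q)\,\E w$.
\end{lem}
\begin{proof}
For a function $\phi$, put
\[
\mathcal R\phi(x)=-\int_0^\infty e^{-u}\,\E\phi\big(e^{-u}x+\sqrt{1-e^{-2u}}\,g\big)\,du.
\]
This solves $\theta''-x\theta'-\theta=\phi$. For $\phi\in\{\psi,\psi^2\}$, the function $\theta=\mathcal R(\phi')$ therefore satisfies
\[
\theta'-x\theta=\phi-\E\phi(g).
\]
Let $\vartheta$ be the odd function with $\vartheta'(0)=0$ and $\vartheta''=\mathcal R(s'')$. Then
\[
\vartheta''-x\vartheta'+\vartheta=\psi.
\]
Indeed, both sides are odd, have the same second derivative, and are orthogonal to $x$ in the Gaussian measure. All these functions are tame on moderate intervals.

Let $\cL$ be the generator of rotations in the coordinates $1,2$, oriented so that $\cL x_1=x_2$ and $\cL x_2=-x_1$. As operators,
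\[
\cL\partial_{01}=\partial_{01}\cL+\partial_{02},\qquad\cL\partial_{02}=\partial_{02}\cL-\partial_{01}.
\]
Let $\Phi_2$ be $\Phi$ with $S_2,S_2'$ in place of $S_1,S_1'$. Near a typical pair we have $\chi_0=1$, so $\cL\Phi_2=0$. There,
\begin{align}
\cL\big(\partial_{01}[\vartheta'(x_1)x_2\Phi_2]-\partial_{02}[\vartheta(x_1)\Phi_2]\big)
&=\partial_{01}\big[\big(\vartheta''(x_1)x_2^2-x_1\vartheta'(x_1)+\vartheta(x_1)\big)\Phi_2\big],\label{eq:r1}\\
\cL[\theta(x_1)x_2\Phi_2]&=\big(\theta'(x_1)x_2^2-x_1\theta(x_1)\big)\Phi_2,\label{eq:r2}\\
\cL[\theta(x_1)\psi(x_1')x_2\chi'\Phi_2]
&=\big(\theta'(x_1)x_2^2-x_1\theta(x_1)\big)\psi(x_1')\chi'\Phi_2\notag\\
&\qquad+\theta(x_1)\dot\psi(x_1')x_2x_2'\chi'\Phi_2.\label{eq:r3}
\end{align}
Here $\dot\psi$ is the derivative of $\psi$. We take $\phi=\psi^2$ in \eqref{eq:r2} and $\phi=\psi$ in \eqref{eq:r3}.

The operator $\cL$ maps each $G_{ac}$, $G_{a*}$ and $x_i$ to a signed sum of at most two such quantities. It can therefore be counted as one more derivative in the proof of Lemma \ref{lem:cut}. So $\cL\chi$ is tame, and $\cL S_2=\sum_{i\ge3}X_{0i}\psi(x_i)\cL\chi$ is an odd sum. Consequently, the three left sides are dominated.

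Make the entries $H_{1c},H_{2c}$, $c\ge3$, Gaussian, and set $H_{12}=X_{01}=X_{02}=0$. The resulting law of $(X,\zeta)$ is invariant under our rotations, so the left sides have mean zero. By Lemma \ref{lem:comp}, their original means are $O(K/q)\E w$. The same holds for the right sides, because all these functions are at most $e^{C\ell^3}$ and atypical pairs have probability at most $2e^{-\ell^5}$.

Replace $\Phi_2$ by $\Phi$, at a cost $O(K/\sqrt n)\E w$. The function $\Phi$ is symmetric in the vertices $2,\dots,n$. By exchangeability, we may replace $x_2^2$ and $x_2x_2'$ by their averages over these vertices. Since $\|x\|_2^2=n$ and $\langle x,x'\rangle=0$, the averages are
\[
1+\frac{1-x_1^2}{n-1}\qquad\text{and}\qquad-\frac{x_1x_1'}{n-1}.
\]
The equations for $\vartheta$ and $\theta$ now give the three claims.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mom}]
Write $M_j(k,k')=\E\chi^jS^{2k}S'^{2k'}$, where $0\le j\le2\ell^2$. Let $k\ge1$. By exchangeability,
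\[
M_j(k,k')=\sqrt n\,\E[\chi^j\psi_1S^{2k-1}S'^{2k'}].
\]
Apply \eqref{eq:step}, and use $S=S_1+X_{01}\psi_1$ and $S'=S_1'+X_{01}\psi_1'$. After differentiating, the explicit factors $X_{01}$ can be set to zero at a cost $O(K/\sqrt n)\E w$. Up to $O(Kq^{-1/2})\E w$, we obtain
\[
\E\,\partial_{01}[\chi^j\psi_1S_1^{2k-1}S_1'^{2k'}]+(2k-1)\E[\chi^j\psi_1^2S_1^{2k-2}S_1'^{2k'}]+2k'\,\E[\chi^j\psi_1\psi_1'S_1^{2k-1}S_1'^{2k'-1}].
\]
By Lemma \ref{lem:rot}, and by the choice of $C_0$,
\begin{equation}\label{eq:rec}
M_j(k,k')=(2k-1)\sigma_n^2M_{j+2}(k-1,k')+O(\ell^{-3})\,\E w.
\end{equation}
The same holds with $I$ and $I'$ exchanged.

We have $M_j\le M_0$ and $\E w=1+M_0(k,0)+M_0(0,k')+M_0(k,k')$. Since $\mu_k\ge1/3$, induction on $k+k'$ gives
\[
M_0(k,k')\le(1+C\ell^{-3})^{k+k'}\mu_k\mu_{k'}.
\]
This is the first claim, and it implies $\E w\le C\mu_k\mu_{k'}$. For $k'=0$, divide \eqref{eq:rec} by $\mu_k$ and iterate. This gives $M_0(k,0)/\mu_k=\E\chi^{2k}+O(k\ell^{-3})$.
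\end{proof}

\section{Proofs of the main theorems}\label{sec:5}

Put $\Sigma(x)=n^{-1/2}\sum_i\psi(x_i)$, so that $S=\chi\Sigma(x)$. For typical $X$, \eqref{eq:deloc} gives $n^{-1/2}|\sum_ix_i|=|x_0|/f\le K_0/q$. By Proposition \ref{prop:smooth}, with probability at least $1-e^{-\ell^2}$, all non-leading eigenvectors have two nodal domains and satisfy
\begin{equation}\label{eq:final}
2|P|-n=\sqrt n\,(\Sigma(x)+o(1)),\qquad2|N|-n=-\sqrt n\,(\Sigma(x)+o(1)).
\end{equation}

Write $S_\alpha$ for $S$ when $I=\{\alpha\}$. By Lemma \ref{lem:gap} with $r=1$, this interval is separated with probability $1-O(1/\ell)$. Also $\P(\ell\nu\le2)=o(1)$. Hence $\P(\chi=1)\to1$ uniformly in $\alpha$, and
\begin{equation}\label{eq:single}
\E S_\alpha^{2k}=(1+o(1))\mu_k\qquad(k\le\ell^2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:one}]
The odd moments of $S_\alpha$ vanish by the symmetry $\zeta\mapsto-\zeta$. So \eqref{eq:single} gives $S_\alpha\to N(0,\sigma^2)$. When $\lambda_\alpha$ is simple, $x$ is $\sqrt nu_\alpha$ with a fair random sign. The result follows from \eqref{eq:final}.
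\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
We use the bounds $(2k/e)^k\le(2k-1)!!\le2(2k/e)^k$.

\emph{Upper bound.} Apply Lemma \ref{lem:gap} with $r=r_0$ and $\delta=\delta_0$. Outside an event of probability $2n\ell^{-\ell}$, the matrix $X$ is typical and no $2r_0$ consecutive non-leading eigenvalues lie within $\delta_0/n$ of each other. Then $\{2,\dots,n\}$ splits into separated intervals of length at most $2r_0$.

Put $k=\lceil(1+D+\eps/2)\ell\rceil$ and $u=\sigma_n\sqrt{2k}$. Fix $I$. Suppose that $X$ is typical, $I$ is separated, and $|\Sigma|\ge u$ somewhere on the sphere of radius $\sqrt n$ in the range of $\Pi$.

On this sphere all coordinates are at most $K_0\sqrt{2r_0}$. By Taylor's formula, $\Sigma$ is within $1/n$ of a polynomial of degree $d=\lceil t_0K_0\ell^2\rceil$. Apply Bernstein's inequality for trigonometric polynomials along great circles. It gives $|\Sigma|\ge(1-2/\ell)u$ on a cap of angular radius $1/(d\ell)$. The normalized measure of this cap is at least $(Cd\ell)^{-2r_0}=n^{-o(1)}$.

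Since $\nu$ is independent of $x$, and $\zeta$ is atypical with probability at most $e^{-\ell^5}$, we get $\E[S^{2k}\mid X]\ge n^{-o(1)}u^{2k}$. By Proposition \ref{prop:mom}, the event under consideration has probability at most
\[
n^{o(1)}\mu_k/u^{2k}\le n^{o(1)}e^{-k}.
\]
There are at most $2r_0n$ intervals, so the total probability is $n^{-D-\eps/2+o(1)}$. With \eqref{eq:final}, this proves the first assertion. The case $D=0$ gives the upper half of the second.

\emph{Lower bound.} Fix a small $\eps>0$, and put
\[
k=\lfloor(1-2\eps)\ell\rfloor,\qquad j=\lfloor\eps k\rfloor,\qquad u_\pm=(1\pm\eps)\sigma_n\sqrt{2k}.
\]
By \eqref{eq:single},
\[
\E S_\alpha^{2k}\mathbf 1_{|S_\alpha|>u_+}\le\frac{2\mu_{k+j}}{u_+^{2j}}\le2(1+\eps)^{-j}\mu_k,\qquad
\E S_\alpha^{2k}\mathbf 1_{|S_\alpha|<u_-}\le2u_-^{2j}\mu_{k-j}\le2(1-\eps)^j\mu_k.
\]
Thus $Y=\sum_{\alpha\ge2}S_\alpha^{2k}\mathbf 1_{u_-\le|S_\alpha|\le u_+}$ has mean $(1+o(1))n\mu_k$. By Proposition \ref{prop:mom},
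\[
\E Y^2\le(1+o(1))n^2\mu_k^2+2nu_+^{2k}\mu_k.
\]
Here $u_+^{2k}/\mu_k\le e^{(1+2\eps)k}=o(n)$. So $\P(Y>0)\ge(\E Y)^2/\E Y^2\to1$. If $Y>0$, then $|\Sigma(\sqrt nu_\alpha)|\ge u_-$ for some $\alpha\ge2$. Apply \eqref{eq:final} and let $\eps\to0$.
\end{proof}

\section{Appendix}

We use two published results. First, by \cite[Corollary 3.12 and Remark 3.13]{BvH},
\begin{equation}\label{eq:norm}
\P(\|H\|>3)\le ne^{-cq^2}.
\end{equation}
Second, we need the following case of \cite[Theorem 2.2]{HKM}, for the centered matrix.

\begin{thm}[He, Knowles, Marcozzi]\label{thm:HKM}
There is an absolute constant $C$ with the following property. Let $z=E+\ii\eta'$ with $1/n<\eta'\le1$, let $r\ge10$, and put
\[
\eps_0=C\Big(\Big(\frac r{q^2}\Big)^{1/4}+\frac r{(n\eta')^{1/6}}+\frac r{q\log(n\eta')}\Big).
\]
If $\eps_0\le1$, then $\P\big(\max_{i,j}|\cG_{ij}(z)-m_{sc}(z)\delta_{ij}|>\eps_0\big)\le n^5e^{-r}$.
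\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:iso}]
Let $k$ and $1/\eps$ be moderate. By Theorem \ref{thm:HKM}, there is a moderate $K'$ such that for $z=E+\ii K'/n$,
\[
\max|\cG_{ij}-m_{sc}\delta_{ij}|\le\eps/6
\]
with probability at least $1-e^{-2k}$. Let $\chi$ be $\cut$ applied to the real and imaginary parts of $6(\cG_{ij}-m_{sc}\delta_{ij})/\eps$. For $i\ne j$, the function $F_{ij}=\chi\cG_{ij}/\eps$ is tame, bounded by one, $\{i,j\}$-odd, and depends only on $H$.

Expand $\E|\sum_{i\ne j}y_iy_j'F_{ij}|^{2k}$ according to the coincidences among the $4k$ indices. By Lemma \ref{lem:parity}, each singleton gains a factor $n^{-1/2}$, up to a total error of at most $1$. Summing over a singleton thus gives at most $n^{-1/2}\max(\|y\|_1,\|y'\|_1)\le1$. Summing over a repeated index gives at most $1$ by the Cauchy--Schwarz inequality. The moment is therefore at most $(4k)^{4k}+1$. Hence
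\[
|\langle y,\cG y'\rangle-m_{sc}\langle y,y'\rangle|\le Ck^2\eps
\]
with probability at least $1-2e^{-2k}$. Take $k=\lceil L+4\ell\rceil$ and $\eps=1/(2Ck^2K)$. A union bound over a grid of mesh $n^{-3}$ in $E$ gives the first claim.

For the second claim, use \eqref{eq:norm}, the bounds $1/8\le|m_{sc}|\le1$, and the identities
\[
G_{00}=-\frac1{f^{-1}+\be^\top\cG\be},\qquad G_{0i}=-G_{00}(\cG\be)_i,\qquad G_{ij}=\cG_{ij}+G_{00}(\cG\be)_i(\cG\be)_j.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gap}]
We adapt the minor argument of \cite{NTV}. Suppose that $X$ is typical and $\lambda_\alpha-\lambda_{\alpha+2r-1}\le\delta/n$. Let $Y$ be the $n\times r$ matrix with columns $x^\alpha,\dots,x^{\alpha+r-1}$. For $J\subset[n]$ with $|J|=r$, let $Y_J$ consist of the rows in $J$.

As in volume sampling \cite{AvB}, the Cauchy--Binet formula gives
\[
\sum_J(\det Y_J)^2=n^r,\qquad\sum_J\|\operatorname{adj}Y_J\|_{HS}^2\le rn^r.
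\]
Also $(\det Y_J)^2\le(rK_0^2)^r$ by Hadamard's inequality. So at least a fraction $\frac12(rK_0^2)^{-r}$ of all sets $J$ satisfy $\|Y_J^{-1}\|^2\le2r$.

Let $u'_\beta$, $\alpha\le\beta<\alpha+r$, be orthonormal eigenvectors of the minor $\tilde A_{J^cJ^c}$ with these indices. By interlacing, their eigenvalues lie in $[\lambda_{\alpha+2r-1},\lambda_\alpha]$. Pairing the eigenvalue equation for $x^\gamma$ with $u'_\beta$ gives
\[
|\sqrt n\langle u'_\beta,\tilde A_{J^cJ}x^\gamma_J\rangle|\le\delta\qquad(\alpha\le\gamma<\alpha+r).
\]
If $\|Y_J^{-1}\|^2\le2r$, it follows that
\begin{equation}\label{eq:sb}
|\sqrt n\langle u'_\beta,\tilde A_{J^ci}\rangle|\le2r\delta\qquad(\alpha\le\beta<\alpha+r,\ i\in J).
\end{equation}

Now fix $J$ and condition on the minor. By \eqref{eq:deloc} for $G(n-r,p)$, outside an event of probability $e^{-\ell^5/2}$ all $\sqrt n\|u'_\beta\|_\infty$ are moderate. For each $i\in J$, \eqref{eq:char} then bounds the characteristic function of the vector $(\sqrt n\langle u'_\beta,\tilde A_{J^ci}\rangle)_\beta$ by $e^{-c\|\theta\|_2^2}$ for $\|\theta\|_\infty\le q/K$. Esseen's inequality, with a product of Fej\'er kernels, bounds the probability of \eqref{eq:sb} for this $i$ by $(Cr\delta)^r$.

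The $r$ columns are independent. Markov's inequality for the number of sets $J$ satisfying \eqref{eq:sb} therefore bounds the probability in the lemma by
\[
2(rK_0^2)^r\big((Cr\delta)^{r^2}+e^{-\ell^5/2}\big)+e^{-\ell^5}\le(K_1\delta)^{r^2}+e^{-\ell^4}.\qedhere
\]
\end{proof}

\end{document}
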